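\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ddim}{ddim}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ein}{in}
\DeclareMathOperator{\eout}{out}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The Universal Traveling Salesman Problem:\\
Low Dimension Implies a Sublogarithmic Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A universal tour of an $n$-point metric space is a linear order on its points,
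and it serves any subset by visiting the subset in that order.
We show that every metric of bounded intrinsic dimension has a universal tour
that serves all subsets within a factor $O((\log n)^{1-c})$ of optimal,
where $c>0$ is an absolute constant.
This covers doubling metrics, and also planar and minor-free graphs.
For these classes the best previous bound was $O(\log n)$.
For arbitrary metrics, $\Omega(\log n)$ is a known lower bound.

In the Euclidean plane we give an explicit order with ratio $(\log n)^{2/3+o(1)}$.
This is the first polynomial improvement on the $O(\log n)$ bound of
Platzman and Bartholdi from 1989; the best bound since then was $O(\log n/\log\log n)$.
\end{abstract}

\section{Introduction}

In the \emph{universal traveling salesman problem}, one tour must be fixed
before the cities are known.
The input is a metric space $(X,d)$ on $n$ points, and the output is a linear order on $X$.
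A request $S\subseteq X$ is served by visiting its points in this order
and returning to the first one.
We denote the length of this tour by $\cost(S)$,
and the length of a shortest tour of $S$ by $\OPT(S)$.
The \emph{competitive ratio} of the order is the maximum of $\cost(S)/\OPT(S)$
over all $S$ with at least two points.
The problem goes back to Platzman and Bartholdi \cite{PB89},
who sorted the plane along a space-filling curve and proved a ratio of $O(\log n)$.

For the ordinary TSP, the role of dimension is well understood.
Arora \cite{Arora98} and Mitchell \cite{Mitchell99} gave polynomial-time approximation
schemes in Euclidean space.
Building on Talwar \cite{Talwar04}, Bartal, Gottlieb and Krauthgamer \cite{BGK}
showed that bounded doubling dimension suffices, so no Euclidean structure is needed.
Their algorithm works on a hierarchical clustering with about $\log n$ levels.
Its main difficulty is to avoid paying once per level,
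and it does so by adapting the clustering to the instance.

A universal tour cannot adapt, and here the payment per level has remained.
The best ratio known for doubling metrics is $O(\log n)$ \cite{JLNRS05},
and the same is true of planar and minor-free graphs \cite{Filtser20}.
On the other hand, some metrics require ratio $\Omega(\log n)$ \cite{GKSS10}.
So the guarantees for low dimension are no better than what is known to be
necessary with no assumption at all.

\begin{question}\label{q:dim}
Does bounded dimension alone imply a universal tour with ratio $o(\log n)$?
\end{question}

In the plane slightly more is known.
Bertsimas and Grigni \cite{BG89} conjectured that every order on the grid has
logarithmic ratio.
Christodoulou and Sgouritsa \cite{CS17} refuted this with an order of ratio
$O(\log n/\log\log n)$.
Their hierarchy has large branching and hence fewer levels,
but it still pays for each of them.
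The known lower bounds are smaller powers of $\log n$ \cite{HKL06,Kravaris24}.

\begin{question}\label{q:plane}
Is the optimal ratio on the planar grid $(\log n)^{1-o(1)}$?
\end{question}

\subsection{Results}

We answer Question~\ref{q:dim} positively, for a notion of dimension that is
much more general than the doubling dimension.
Call $X$ \emph{$(k,\sigma)$-coverable} if for every $r>0$ we can write
$X=U_1\cup\dots\cup U_k$, where each $U_i$ is a union of \emph{clusters}
of diameter at most $\sigma r$ whose pairwise distances exceed $r$.
In other words, $X$ has Assouad--Nagata dimension at most $k-1$, with constant $\sigma$.

\begin{theorem}\label{thm:main}
For fixed $k$ and $\sigma$, every $(k,\sigma)$-coverable metric on $n$ points
has a universal tour with competitive ratio $O((\log n)^{42/43})$.
\end{theorem}

Doubling metrics are coverable (Section~\ref{sec:prelim}).
So are the shortest-path metrics of weighted graphs that are planar,
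have bounded genus \cite{BBEGLPS}, or exclude a fixed minor \cite{Liu23},
with $k$ and $\sigma$ depending only on the class.
Given the clusters, the order can be computed in randomized polynomial time.
We have not optimized the exponent.

The answer to Question~\ref{q:plane} is negative.

\begin{theorem}\label{thm:plane}
Every set of $n$ points in the Euclidean plane has a universal tour with
competitive ratio $O((\log n)^{2/3}(\log\log n)^{4/3})$.
\end{theorem}

We prove no new lower bound, and the optimal exponents remain open.
Our orders depend on $n$, as does the order of \cite{CS17}.
They do not settle the variant in which a single order on the whole square
is judged as a function of $|S|$.

\subsection{Techniques}

We start from the hierarchical clustering framework of \cite{Talwar04,BGK}.
Section~\ref{sec:hier} writes the cost of a hierarchical order as a sum of
\emph{excesses}, one per cell.
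A cell has almost no excess if the request looks like a straight curve inside it
and the children of the cell are visited in their order along that curve.
We add two ideas.

The first is to make the cells \emph{thin}.
Suppose that all cuts are nearly level sets of one Lipschitz function $u$.
Then the order is monotone along every curve on which $u$ grows at some small rate $\gamma$,
and such a curve pays almost nothing.
The price is that cells have aspect ratio $1/\gamma$,
so a request that does not look like a straight curve may pay a power of $1/\gamma$.
But a short tour can fail to look straight only at few scales.

A curve that runs along the level sets of $u$ would still pay at every level.
The second idea is therefore to let $u$ \emph{change slowly with the scale}.
A curve can keep up with the level sets only by bending, and bending costs length.
In the plane $u$ is a rotating linear function, and we measure the cost of bending
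by a rotating norm (Section~\ref{sec:plane}).
A general metric has no linear functions.
There we use combinations of distance functions taken from widely spaced scales,
and show by a stopping argument that a curve cannot be orthogonal to all of them for long
(Section~\ref{sec:general}).

\subsection{Related work}

Hajiaghayi, Kleinberg and Leighton \cite{HKL06} proved a lower bound of
$\Omega((\log n/\log\log n)^{1/6})$ for the grid.
Kravaris \cite{Kravaris24} showed that every order on the unit square
has arbitrarily large requests $S$ of ratio $\Omega((\log|S|/\log\log|S|)^{1/2})$.
The bound $\Omega(\log n)$ holds for a class of orders that includes
the classical space-filling curves \cite{BG89,EM20}.
Erschler and Mitrofanov \cite{EM23} proved a logarithmic upper bound for spaces
of finite Assouad--Nagata dimension.
For arbitrary metrics the ratio $O(\log^2 n)$ is achievable \cite{GHR06}.

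The universal \emph{Steiner tree} problem has ratio $\Omega(\log n/\log\log n)$
already in the plane \cite{AA93,JLNRS05}.
Theorem~\ref{thm:plane} thus separates the two problems.

Several of our tools are borrowed.
Polylogarithmic branching appears in both \cite{BGK} and \cite{CS17}.
It is classical that the Lebesgue order (or $Z$-order) is monotone along lines of
positive slope; our planar order is assembled from sheared copies of it.
The principle that a short curve is straight at most scales is due to Jones \cite{Jones90},
and Lemma~\ref{lem:strands} is a crude metric substitute for his theorem.
Treating the slopes of a Lipschitz function as a martingale is standard in
quantitative differentiation.

\subsection{Preliminaries}\label{sec:prelim}

Throughout, $S\subseteq X$ is a request with at least two points, and $\ell=\OPT(S)$.
The \emph{oscillation} of a real function on a set is its supremum minus its infimum.
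Logarithms are to base $2$.

\paragraph{Doubling dimension.}
The doubling dimension $\ddim(X)$ is the least $m$ such that every ball is covered by
$2^m$ balls of half the radius.
Given $r$, take a maximal set of points at pairwise distances above $r$,
and assign each point of $X$ to a nearest one.
Color the chosen points greedily so that two of them within distance $3r$ get different colors.
This uses $2^{O(\ddim(X))}$ colors, so $X$ is $(2^{O(\ddim(X))},2)$-coverable.

\paragraph{Flatness in the plane.}
Let $\Gamma\subset\R^2$ be a compact connected set of finite length.
For a dyadic square $Q$ of side $|Q|$, let $3Q$ be the concentric square of side $3|Q|$.
Let $\beta(Q)|Q|$ be the width of a narrowest strip containing $\Gamma\cap 3Q$.

\begin{theorem}[Jones \cite{Jones90}]\label{thm:jones}
$\sum_Q\beta(Q)^2|Q|=O(\len(\Gamma))$, where the sum is over all dyadic squares.
\end{theorem}

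\subsection{Local behavior of short networks}\label{sec:strands}

This subsection is needed only for Theorem~\ref{thm:main}.
We embed $X$ isometrically in the normed space $\EE=\ell_\infty^n$.
A \emph{network} is a finite connected graph drawn in $\EE$ with straight edges,
which may overlap. Its length is the sum of the lengths of its edges.
Let $W(\rho)$ be the infimum length of a network that passes within distance $\rho$
of every point of $S$.
The function $W$ is nonincreasing and lies between $0$ and $\ell$.
The \emph{slack} of a walk is its length minus the distance between its endpoints.

The next lemma says that if $W$ changes little across a range of scales,
then in this range most of $S$ looks like a family of isolated, nearly straight walks.

\begin{lemma}\label{lem:strands}
Let $0<\rho\le R/100$ and $\Delta=W(\rho)-W(5R)+2R$.
There are two families of polygonal walks in $\EE$,
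called \emph{irregular} and \emph{regular}, such that:
\begin{enumerate}
\item[(i)] There are $O(\Delta/R)$ irregular walks, each of length at most $R$.
\item[(ii)] Each regular walk has length in $[3R,4R]$.
Their total length is $O(\ell)$ and their total slack is $O(\Delta)$.
\item[(iii)] For every $x\in S$, either an irregular walk passes within $\rho$ of $x$,
or some regular walk passes within $\rho$ of every $y\in S$ with $d(x,y)\le R/50$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a network $\Gamma$ within $\rho$ of every point of $S$,
of length at most $\min\{\ell,W(\rho)+R\}$.
By detaching edges at one end we may assume that it is a tree, and we root it.
We use the following consequence of the definition of $\Delta$:
\begin{equation}\label{eq:save}
\text{a network within $4R$ of every point of $\Gamma$ has length at least $\len(\Gamma)-\Delta$.}
\end{equation}

The \emph{trunk} consists of the root and all points of $\Gamma$ that have a
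descendant at tree distance at least $R$.
The components of the rest are \emph{twigs}.
Every point of $\Gamma$ is within $R$ of the trunk,
so by \eqref{eq:save} the twigs have total length at most $\Delta$.
Below each non-root leaf of the trunk hangs twig length at least $R$.
As $\Delta\ge R$, the trunk splits into $O(\Delta/R)$ downward paths
with no interior branch points.
Cut each path into \emph{segments} of length $R$ and at most one shorter leftover.
Segments and leftovers are called \emph{pieces};
a trunk consisting only of the root counts as one leftover.
Assign each twig to one piece that contains its point of attachment.

Call a segment $e$ \emph{plain} if it is preceded and followed on its path
by segments $e^-$ and $e^+$, and the twigs of these three have total length at most $R/100$.
All but $O(\Delta/R)$ pieces are plain segments.
For plain $e$, let $\pi_e$ be the walk that runs through $e^-,e,e^+$
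and traverses each of their twigs twice.
The triples $e^-ee^+$ fall into three classes of nonoverlapping triples.
Replace the triples of one class by straight edges, and drop all twigs.
By \eqref{eq:save} this saves at most $\Delta$.
Hence the walks $\pi_e$ satisfy (ii).

Order the pieces by the depth of their upper endpoints, breaking ties arbitrarily.
A plain segment $e$ is \emph{covered} if it lies within distance $R/4$ (in $\EE$)
of an earlier plain segment other than $e^-$. Fix such a segment $g(e)$.
We claim that there are $O(\Delta/R)$ covered segments.
Let $e$ conflict with $e^+$ and with $g(e)^+$.
The conflict digraph has out-degree at most two and no loops,
so we can select a fifth of the covered segments with no conflicts among them.
In the trunk, for each selected $e$, delete $e^-$ and add an edge of length
at most $R/4$ from $e$ to $g(e)$.
Neither $e$ nor $g(e)$ is deleted.
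So every surviving piece is joined to the root or to an earlier surviving piece,
and the result is connected.
It passes within $2R$ of every point of $\Gamma$,
and it saves at least $3R/4$ per selected segment.
The claim follows from \eqref{eq:save}.

Let $\Gamma'$ be the union of the covered segments and the pieces that are not plain,
together with their twigs.
It can be traversed by $O(\Delta/R)$ walks of length at most $R/20$.
Two uncovered plain segments are more than $R/4$ apart unless they are consecutive.
So each of these short walks comes within $R/20$ of at most two of them.
Call an uncovered plain segment \emph{exposed} if it is within $R/20$ of $\Gamma'$;
there are $O(\Delta/R)$ such segments.
The irregular walks traverse $\Gamma'$ and the exposed segments with their twigs,
which gives (i).
The regular walks are the walks $\pi_e$ of the remaining segments.

Finally, suppose that $x$ is within $\rho$ of a remaining segment $e$ or of its twigs,
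and let $d(x,y)\le R/50$.
A point of $\Gamma$ nearest to $y$ is within $2\rho+R/50+R/100\le R/20$ of $e$,
so it is not in $\Gamma'$.
It therefore lies on an uncovered plain segment within $R/4$ of $e$,
or on a twig of such a segment.
That segment is $e^-$, $e$ or $e^+$, which proves (iii).
\end{proof}

\section{Universal tours via hierarchical clustering}\label{sec:hier}

Consider a sequence of nested partitions of $X$ into intervals of the order.
They are indexed by \emph{levels} and get finer as the level grows.
Once $S$ is fixed, a \emph{cell} is a nonempty intersection of $S$ with a part.
The \emph{children} of a cell are the cells of the next level that it contains.

In every cell $C$ choose two points $\ein(C),\eout(C)\in C$.
If $C$ has children $C_1,\dots,C_b$, listed in order, its \emph{polygon} is
\[
\ein(C),\ \ein(C_1),\ \eout(C_1),\ \dots,\ \ein(C_b),\ \eout(C_b),\ \eout(C).
\]
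The \emph{excess} $\ex(C)$ is the length of the polygon minus $d(\ein(C),\eout(C))$.
Clearly
\begin{equation}\label{eq:trivial}
0\le\ex(C)\le 3b\cdot\diam(C).
\end{equation}

\begin{lemma}\label{lem:telescope}
Let $t_*\le t^*$ be levels. Suppose that there are $N$ cells at level $t_*$,
and that the cells at level $t^*$ have diameter at most $\eta$. Then
\[
\cost(S)\le 2N\diam(S)+2|S|\eta+\sum_{t_*\le t<t^*}\ \sum_{C\text{ at level }t}\ex(C).
\]
\end{lemma}

\begin{proof}
Consider the walk that starts at $\ein(C)$, visits $C$ in order and ends at $\eout(C)$.
Let $p(C)$ be its length minus $d(\ein(C),\eout(C))$.
At level $t^*$ we have $p(C)\le 2|C|\eta$.
In the polygon of a cell, replace each edge from $\ein(C_i)$ to $\eout(C_i)$ by
the walk of $C_i$. After shortcutting, this gives $p(C)\le\ex(C)+\sum_i p(C_i)$.
Finally, concatenate the walks of the $N$ cells at level $t_*$.
\end{proof}

\paragraph{The bottleneck.}
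Take a standard hierarchy in a doubling metric, with constant branching
and cells of diameter $O(2^{-t})$ at level $t$.
For $2^{-t}\le\ell$, the request meets $O(\ell\,2^t)$ cells,
so by \eqref{eq:trivial} the level has total excess $O(\ell)$.
Only $O(\log n)$ levels lie between the scales $\ell$ and $\ell/n$,
and we recover the ratio $O(\log n)$.
For the classical orders, even a request lying on one straight line can have excess
$\Omega(\ell)$ per level.
To do better, we need an order under which \emph{every} request has small excess
at most levels.

\section{A universal tour for the plane}\label{sec:plane}

In this section we prove Theorem~\ref{thm:plane}.
Let $a$ be a sufficiently large parameter, and put
$\omega=1/a$ and $w=\lceil\log(6a^3)\rceil$.

\subsection{The order}

For an integer $t$, let $f_t(x)=x_1\cos(t\omega)+x_2\sin(t\omega)$. Note that
\begin{equation}\label{eq:three}
f_{t-1}+f_{t+1}=2\cos(\omega)f_t .
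\end{equation}
Level $s$ has \emph{width} $h_s=2^{-s}$ and belongs to \emph{stage} $t(s)=\floor{s/w}$.
A \emph{box} of level $s$ is a set on which the pair
\[
\bigl(\floor{f_t(x)/h_s},\ \floor{f_{t+1}(x)/h_s}\bigr),\qquad t=t(s),
\]
is constant. This pair is the \emph{index} of the box.
A box is a thin rhombus of diameter at most $3ah_s$.
Within one stage the boxes are nested.

We use the stages $t_0,\dots,t_1$.
Here the first level of stage $t_0$ has width larger than $\diam(X)$,
and each box of the last level of stage $t_1$ contains at most one point of $X$.
Put $x^{(t_1+1)}=x$.
For $t\le t_1$, let $x^{(t)}$ be the center of the box that contains $x^{(t+1)}$
at the last level of stage $t$.
For a level $s$ of stage $t$,
\begin{equation}\label{eq:snap}
\|x-x^{(t+1)}\|\le 6a\,2^{-w}h_s\le\omega^2h_s .
\end{equation}
The \emph{key} of $x$ at level $s$ is the index of the level-$s$ box containing $x^{(t(s)+1)}$.
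We order $X$ lexicographically by the sequence of keys, coarsest level first.
Two points lie in the same part at level $s$ if their keys agree up to level $s$.
In a cell of level $s$, we let $\ein$ and $\eout$ minimize and maximize $f_{t(s)}$.

Rounding $x$ to $x^{(t+1)}$ prevents the cuts of many old stages from
accumulating near one point.

\begin{lemma}\label{lem:mult}
Let $t=t(s)$. A subset of $S$ on which $f_t$ and $f_{t+1}$ oscillate by $O(h_s)$
meets $O(1)$ cells of level $s$.
Every cell of level $s$ has $O(1)$ children and diameter at most $4ah_s$.
\end{lemma}

\begin{proof}
The key at level $s$ determines the earlier keys of stage $t$,
and $x^{(t-1)}$ determines all keys of earlier stages.
By \eqref{eq:snap}, the key at level $s$ takes $O(1)$ values on the subset.
The points $x^{(t)}$ and $x^{(t+1)}$ lie in the same box of level $s$.
So $f_t$ and $f_{t+1}$ oscillate by $O(h_s)$ on the points $x^{(t)}$,
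and by \eqref{eq:three} so does $f_{t-1}$.
Hence $x^{(t-1)}$ also takes $O(1)$ values.

On a cell of level $s$, the functions $f_t$ and $f_{t+1}$ oscillate by at most $2h_s$,
and so $f_{t+2}$ oscillates by $O(h_s)$.
The first assertion, applied at level $s+1$, bounds the number of children.
The diameter bound follows from \eqref{eq:snap}.
\end{proof}

\subsection{The excess of a cell}

Let $\Gamma$ be an optimal tour of $S$, drawn as a closed polygon.
For a dyadic square $Q$, let $\theta_Q$ be the direction of the strip that defines $\beta(Q)$.
Put
\[
G(\theta)=\frac{\omega^2}{\omega^2+\cos^2\theta}.
\]
Thus $G(\theta-t\omega)$ is close to $1$ when direction $\theta$ runs along the
cuts of stage $t$, and it is small otherwise.
Changing $\theta$ by $O(\omega)$ changes $G(\theta)$ by at most a constant factor.

Let $C$ be a cell of level $s$.
We \emph{assign} it to a dyadic square $Q$ that meets $C$,
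whose side is the least power of two that is at least $\max\{\diam(C),h_s\}$.
Then $C\subseteq 3Q$ and $h_s\le|Q|\le 8ah_s$.

\begin{lemma}\label{lem:square}
The cells of level $s$ assigned to $Q$ have total excess $O(a^2\beta(Q)^2|Q|)$
if $\beta(Q)\ge\omega$. Otherwise their total excess is
\[
O\Bigl(|Q|\,\bigl(a^2\beta(Q)^2+G(\theta_Q-t(s)\omega)+\omega\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Write $t=t(s)$ and $\beta=\beta(Q)$.
Let $\mu=|\cos(\theta_Q-t\omega)|$ be the slope of $f_t$ along the strip.

We first count the cells.
On $S\cap3Q$, the function $f_t$ oscillates by $O((\mu+\beta)|Q|)$,
and $f_{t+1}-f_t$ oscillates by $O(\omega|Q|)=O(h_s)$.
By Lemma~\ref{lem:mult}, this set meets $O(1+(\mu+\beta)|Q|/h_s)$ cells.
If $|Q|=h_s$, this is $O(1)$.
Otherwise an assigned cell contains two points at distance more than $|Q|/2$
whose $f_t$-values differ by at most $2h_s$.
Then $\mu|Q|=O(h_s+\beta|Q|)$.
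In both cases $O(1+a\beta)$ cells are assigned to $Q$.

By \eqref{eq:trivial}, each of them has excess $O(|Q|)$.
This proves the lemma if $\beta\ge\omega$, and also if $\mu<4\omega$,
since then $G(\theta_Q-t\omega)\ge1/17$.

Now let $\beta<\omega$ and $\mu\ge4\omega$, so that $O(1)$ cells are assigned.
Let $p$ be the coordinate along the strip, oriented so that
$f_t$, $f_{t+1}$ and $f_{t+2}$ all have slope at least $\mu/2$ along it. Put
\[
\varepsilon=4(\beta|Q|+\omega^2h_s)/\mu .
\]
Suppose that $x,y$ lie in an assigned cell $C$ and $p(y)-p(x)\ge\varepsilon$.
Then each of the three functions is larger at $y$ than at $x$ by at least $2\omega^2h_s$.
By \eqref{eq:snap}, the child containing $y$ does not precede the child containing $x$.
It follows that along every edge of the polygon of $C$,
the coordinate $p$ decreases by less than $\varepsilon$.
The polygon has $O(1)$ edges, and the length of each exceeds its change in $p$
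by at most $\beta|Q|$.
Hence $\ex(C)=O(\varepsilon)$.
To finish, note that $\beta/\mu\le a^2\beta^2+\omega^2/\mu^2$,
that $\omega^2/\mu^2\le2G(\theta_Q-t\omega)$, and that $\omega^2/\mu\le\omega$.
\end{proof}

\subsection{A curve cannot follow the rotation}

Theorem~\ref{thm:jones} bounds the first term in Lemma~\ref{lem:square}.
The next lemma will bound the second.
For a vector or an edge $e$, we write $|e|$ for its length and $\theta_e$ for its direction.

\begin{lemma}\label{lem:norm}
Let $\Gamma_i,\Gamma_{i+1},\dots,\Gamma_{i+m}$ be polygonal paths of length at most $\ell$,
each obtained from the next one by omitting vertices. Then
\[
\sum_{t=i}^{i+m-1}\ \sum_{e\in\Gamma_t}|e|\,G(\theta_e-t\omega)=O\bigl((a^2+m\omega)\,\ell\bigr).
\]
\end{lemma}

\begin{proof}
The mean of $G$ over its period $\pi$ is $\bar G=\omega/\sqrt{1+\omega^2}\le\omega$,
and $|G'|\le1/\omega$.
Define $\chi$ by $\chi(0)=0$ and $\chi'=(\bar G-G)/\omega$.
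Then $\chi$ has period $\pi$, and $|\chi|\le2\pi$ and $|\chi''|\le\omega^{-2}$.
The function $H=1+\omega^2\chi/4$ takes values in $[3/4,5/4]$ and satisfies $H+H''>0$.
Therefore
\[
\|e\|_t=|e|\,H(\theta_e-t\omega)
\]
is a norm on $\R^2$.
Let $\Psi_t=\sum_{e\in\Gamma_t}\|e\|_t$, so that $0\le\Psi_t\le2\ell$.
The triangle inequality gives $\Psi_{t+1}\ge\sum_{e\in\Gamma_t}\|e\|_{t+1}$.
Moreover, for an absolute constant $c>0$,
\[
\chi(\theta-\omega)-\chi(\theta)=\frac1\omega\int_{\theta-\omega}^{\theta}(G-\bar G)
\ge c\,G(\theta)-\omega .
\]
Hence
\[
\Psi_{t+1}-\Psi_t\ge\frac{\omega^2}{4}\Bigl(c\sum_{e\in\Gamma_t}|e|\,G(\theta_e-t\omega)-\omega\ell\Bigr),
\]
and the lemma follows by summing over $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Apply Lemma~\ref{lem:telescope} from the first level with $h_s\le\diam(S)$
to the first level with $4ah_s\le\ell/n$, or to the last level if that comes sooner.
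By Lemma~\ref{lem:mult} there are $O(1)$ cells at the top,
so the first two terms are $O(\ell)$.

The squares that receive cells meet $S$ and have side $2^{-j}\le2\diam(S)$,
where $j$ ranges over an interval of $L=O(\log(an))$ integers.
For each $j$, their sides sum to $O(\ell)$.
A square of side $2^{-j}$ receives cells from $O(\log a)$ levels $s$,
and these satisfy $|t(s)-t(j)|\le1$.
By Lemma~\ref{lem:square} and Theorem~\ref{thm:jones},
\begin{equation}\label{eq:planesum}
\cost(S)=O(\log a)\cdot\Bigl(a^2\ell+L\omega\ell
+\sum_j\ \sum_{\substack{|Q|=2^{-j}\\ \beta(Q)<\omega}}|Q|\,G(\theta_Q-t(j)\omega)\Bigr).
\end{equation}

To bound the last sum we build polygons $\Pi_j$, from fine to coarse.
Put $\delta_j=2^{-j}/100$, and let $j^*$ be the largest $j$ in the range.
Let $\Pi_{j^*+1}$ be $\Gamma$, subdivided into edges of length at most $\delta_{j^*}$.
To obtain $\Pi_j$ from $\Pi_{j+1}$, keep the first vertex,
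then repeatedly keep the first later vertex at distance at least $\delta_j$
from the previously kept one, and finally keep the last vertex.
By induction, the edges of $\Pi_j$ have length at most $2\delta_j$,
and every point of $\Gamma$ is within $3\delta_j$ of a vertex of $\Pi_j$.
All edges except possibly the last have length at least $\delta_j$.
There is at least one such long edge, because $\diam(S)\ge50\delta_j$.

Thus for each $Q$ in the sum, some edge $e$ of $\Pi_j$ of length at least $|Q|/100$
has both endpoints in $\Gamma\cap3Q$.
Since $\beta(Q)<\omega$, its direction is within $O(\omega)$ of $\theta_Q$ modulo $\pi$.
Each edge serves $O(1)$ squares.
So the last sum in \eqref{eq:planesum} is
\[
O\Bigl(\sum_j\sum_{e\in\Pi_j}|e|\,G(\theta_e-t(j)\omega)\Bigr).
\]
Fix a residue of $j$ modulo $w$.
The corresponding polygons, followed by $\Pi_{j^*+1}$,
satisfy the hypothesis of Lemma~\ref{lem:norm} with $m\le L/w+1$.
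Summing over the $w$ residues gives $O((a^2w+L\omega)\ell)$. Altogether,
\[
\cost(S)=O\bigl(a^2\log^2a+(\log a)\log(an)/a\bigr)\cdot\ell .
\]
The theorem follows by taking $a=\Theta((\log n/\log\log n)^{1/3})$.
\end{proof}

\section{Obtaining a sublogarithmic ratio in bounded dimension}\label{sec:general}

We now prove Theorem~\ref{thm:main}.
Implicit constants in this section may depend on $k$ and $\sigma$.
Let $K$ be an integer that is sufficiently large in terms of $k$ and $\sigma$, and put
\[
\gamma=K^{-4},\qquad \delta=K^{-6},\qquad r_t=n\diam(X)\,K^{-t}.
\]
Note that $\delta r_t=\gamma r_{t+2}=r_{t+6}$.
For each scale $r$ fix a cover $U_1,\dots,U_k$ as in the definition of coverability.
Define $1$-Lipschitz functions on $\EE$ by
\[
\xi_{r,i}(z)=\min\{r,\dist(z,U_i)\},\qquad i=1,\dots,k .
\]

\subsection{The order}

We begin with a thin partition at a single scale.

\begin{lemma}\label{lem:boxes}
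Let $u:\EE\to\R$ be $1$-Lipschitz and let $r>0$.
There is a partition of $X$ into linearly ordered \emph{boxes} such that:
\begin{enumerate}
\item[(a)] Each box has diameter at most $(\sigma+1)r$, and $u$ oscillates on it by at most $\gamma r$.
\item[(b)] If $u(y)-u(x)\ge\gamma\,d(x,y)$, then the box of $y$ does not precede the box of $x$.
\item[(c)] For $M\ge1$, a set of diameter at most $r/2$ on which $u$ oscillates by at most
$M\gamma r$ meets $O(M)$ boxes.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=\gamma r/20$, $f_0=u$ and $f_i=u+\gamma\xi_{r,i}$ for $1\le i\le k$.
The key of $x$ is the vector $(\floor{f_i(x)/h})_{i=0}^k$.
On the points with a given key, $u$ oscillates by less than $h$
and each $\xi_{r,i}$ by less than $r/10$.
Choose $i$ such that one of these points lies in $U_i$.
Then each of them is within $r/10$ of exactly one cluster of $U_i$,
and we split them into boxes according to this cluster.
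Distinct boxes with the same key are more than $4r/5$ apart.
Order the boxes lexicographically by key, breaking ties arbitrarily.

Part (a) is immediate.
In (b) we have $f_i(y)\ge f_i(x)$ for every $i$, so the key of $y$ is not smaller.
If the keys are equal, then $d(x,y)\le h/\gamma=r/20$, and the boxes coincide.
In (c), the first entry of the key takes $O(M)$ values.
Given this entry, each other entry takes at most $22$ values.
Finally, the set meets at most one box with a given key.
\end{proof}

\paragraph{The hierarchy.}
We specify $1$-Lipschitz functions $u_0,u_1,\dots$ below.
The boxes of level $t\ge0$ are given by Lemma~\ref{lem:boxes} for $u_t$ and $r_t$.
Choose a representative point in each box.
For large $t$ the boxes are single points, and we put $x^{(t)}=x$.
In general, $x^{(t)}$ is the representative of the level-$t$ box containing $x^{(t+1)}$.
To compare two points $x$ and $y$, take the least $t$ with $x^{(t)}\ne y^{(t)}$
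and compare the level-$t$ boxes of these two representatives.
The parts at level $t$ are the sets on which $x^{(t)}$ is constant.
In a cell of level $t$, we let $\ein$ and $\eout$ minimize and maximize $u_t$.

By Lemma~\ref{lem:boxes}(a) we have $d(x,x^{(t)})\le2(\sigma+1)r_t$.
So cells of level $t$ have diameter at most $4(\sigma+1)r_t$.
If $Y\subseteq S$ has diameter at most $r_t/4$, then the points $y^{(t+1)}$ for $y\in Y$
form a set of diameter at most $r_t/2$.
By Lemma~\ref{lem:boxes}(c),
\begin{equation}\label{eq:crude}
\text{a subset of $S$ of diameter at most $r_t/4$ meets $O(K^4)$ cells of level $t$.}
\end{equation}
Cut an optimal tour into arcs of length at most $r_{t+1}/4$
and apply \eqref{eq:crude} and \eqref{eq:trivial}. This shows that
\begin{equation}\label{eq:level}
\text{if $r_t\le\ell$, then the cells of level $t$ have total excess $O(K^5\ell)$.}
\end{equation}

Call level $t$ \emph{steady} if $u_t=u_{t+1}=\dots=u_{t+5}$.
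For steady $t$, apply the oscillation bound of Lemma~\ref{lem:boxes}(a)
at levels $t+2,\dots,t+5$, and the diameter bound at all later levels. We get
\begin{equation}\label{eq:displace}
|u_t(x)-u_t(x^{(t+2)})|=O(\delta r_t).
\end{equation}

\paragraph{The functions $u_t$.}
We group consecutive levels as follows.
A \emph{phase} consists of $K^6$ levels.
A \emph{round} consists of $P=K^5$ phases, that is, $K^{11}$ levels.
An \emph{epoch} consists of $K^{18}$ rounds.
A \emph{block} consists of $K^2$ epochs, that is, $B=K^{31}$ levels.

The \emph{scale} of an epoch with first level $\tau$ is $\hat r=r_{\tau-11}/(2\sigma+2)$.
The epoch contributes the $k$ functions $\xi_{\hat r,i}$ to its block.
Each block thus has $D=kK^2$ functions, which we regard as a map $F:\EE\to\R^D$.
In the $p$-th phase of each round of the block we use
\[
u_t=\langle\nu_p,F\rangle ,
\]
where the vectors $\nu_p$ come from the next lemma.
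They satisfy $\|\nu_p\|_1\le1$, so $u_t$ is $1$-Lipschitz.
Put $\kappa=1/(320(\sigma+1))$.

\begin{lemma}\label{lem:list}
There are $\nu_1,\dots,\nu_P\in[-1/D,1/D]^D$ with the following property.
For every $V\in[-1,1]^D$ with $\|V\|_\infty\ge\kappa$,
only $O(P/K^2)$ indices $p$ satisfy $|\langle\nu_p,V\rangle|<2\gamma$.
\end{lemma}

\begin{proof}
Choose the vectors independently and uniformly.
Fix $V$, and condition on all entries of $\nu_p$ except one where $|V_i|\ge\kappa$.
This shows that
\[
\Pr\bigl[\,|\langle\nu_p,V\rangle|\le3\gamma\,\bigr]\le q,
\qquad\text{where } q=3\gamma D/\kappa=\Theta(K^{-2}).
\]
By the Chernoff bound, more than $2qP$ indices have this property with
probability at most $e^{-qP/3}=e^{-\Omega(K^3)}$.
The admissible vectors $V$ have a $\gamma$-net in $\ell_\infty$ of size
$(3/\gamma)^D=e^{O(K^2\log K)}$.
Moving $V$ to the net changes $\langle\nu_p,V\rangle$ by at most $\gamma$,
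so a union bound completes the proof.
\end{proof}

This is the only random step of the construction, and it does not depend on the request.

\subsection{The cost of a block}

Most of the work lies in the following bound.

\begin{lemma}\label{lem:block}
Consider a block with first level $t_0$.
Put $R=r_{t_0-11}$, $\rho=r_{t_0+B+5}$ and $\Delta=W(\rho)-W(5R)+2R$.
If $R\le\ell$, then the cells at the levels of the block have total excess
\[
O(K^{42}\Delta+B\ell/K).
\]
\end{lemma}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_*$ be the first level with $r_t\le\ell$.
By \eqref{eq:crude} it has $O(K^5)$ cells.
Let $t^*$ be the first level that begins a block and satisfies $r_t\le\ell/n$.
Then $t^*-t_*=O(\log n+B)$, and the first two terms of Lemma~\ref{lem:telescope}
are $O(K^5\ell)$.

All but at most $B+11$ of the levels from $t_*$ to $t^*-1$
lie in blocks to which Lemma~\ref{lem:block} applies.
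By \eqref{eq:level}, the exceptional levels cost $O(K^{36}\ell)$.
Every scale belongs to at most two of the ranges $[\rho,5R]$,
and the values $R\le\ell$ decrease geometrically.
Since $W$ is monotone and bounded by $\ell$, the values $\Delta$ sum to $O(\ell)$.
Therefore
\[
\cost(S)=O\bigl(K^{42}+(\log n)/K\bigr)\cdot\ell ,
\]
and we take $K=\Theta((\log n)^{1/43})$.
\end{proof}

For the rest of the section, fix a block as in Lemma~\ref{lem:block}
and the walks given by Lemma~\ref{lem:strands}.
Note that $\rho\le\delta r_t$ for every level $t$ of the block.
Suppose that $x\in S$ is not within $\rho$ of an irregular walk.
Then we fix a regular walk as in Lemma~\ref{lem:strands}(iii),
and a point of that walk within $\rho$ of $x$.
We call this point the \emph{anchor} of $x$.

\paragraph{Slopes.}
Parametrize a regular walk by arc length, as $\pi:[0,\lambda]\to\EE$.
For $j\ge t_0-11$, divide $[0,\lambda]$ into $K^{j-t_0+11}$ equal \emph{$j$-intervals}.
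Their length lies in $[3r_j,4r_j]$.
Let $V_j(s)\in[-1,1]^D$ be the increment of $F\circ\pi$ over the $j$-interval containing $s$,
divided by the length of that interval.
For uniformly random $s$, the sequence $V_j(s)$ is a martingale.

The \emph{reference intervals} of a round with first level $\tau$ are the $(\tau-10)$-intervals.
We write $V(I)$ for the value of $V_{\tau-10}$ on a reference interval $I$.
For this round put
\[
Z=\|V_{\tau+K^{11}+6}-V_{\tau-10}\|_2 .
\]
Martingale increments are orthogonal, and each increment is used by at most two rounds. So
\begin{equation}\label{eq:qv}
\sum_{\text{rounds}}\int_0^\lambda Z^2\le2D\lambda .
\end{equation}

Next, let $g(s)=\|\pi(s)-\pi(0)\|$, and for $J=[s,s']$ put $E(J)=|J|-(g(s')-g(s))$.
Then $E$ is nonnegative and additive, $E([0,\lambda])$ is the slack of $\pi$, and
\begin{equation}\label{eq:chord}
\|\pi(s')-\pi(s)\|\ge|J|-E(J).
\end{equation}

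\paragraph{Good and bad cells.}
Let $t$ be a level of the block, and put $A=10(\sigma+1)$.
In what follows, $Z$ and the reference intervals are those of the round containing $t$.
A parameter $s$ is \emph{bad} at level $t$ if one of the following holds:
\begin{itemize}
\item $s$ lies in an interval $J$ with $|J|\ge r_t$ such that
$E(J)>\delta|J|$ or $\int_JZ>\delta|J|$;
\item $s$ is within $Ar_t$ of an endpoint of a reference interval.
\end{itemize}
A cell of level $t$ is \emph{good} if one of its points has an anchor whose parameter is not bad.
We choose one such anchor, and \emph{assign} the cell to the reference interval that contains it.
All other cells are \emph{bad}.

\begin{lemma}\label{lem:bad}
The bad cells at all levels of the block have total excess $O(K^{42}\Delta+B\ell/K)$.
\end{lemma}

\begin{proof}
If $\int_JZ>\delta|J|$, then $\int_JZ^2>\delta^2|J|$ by Cauchy--Schwarz.
By the Vitali covering lemma, the parameters of one walk that are bad at level $t$ have measure
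\[
O\Bigl(\delta^{-1}E([0,\lambda])+\delta^{-2}\int_0^\lambda Z^2+K^{-10}\lambda\Bigr).
\]
Let $m_t$ be the total measure of bad parameters over all regular walks.
By Lemma~\ref{lem:strands}(ii) and \eqref{eq:qv},
\[
\sum_tm_t=O\bigl(BK^6\Delta+K^{12}\cdot K^{11}\cdot K^2\ell+BK^{-10}\ell\bigr)
=O(K^{37}\Delta+K^{25}\ell).
\]
The bad parameters form a union of intervals of length at least $r_t$.
Every point of a bad cell is within $\rho$ of an irregular walk or of a bad parameter.
So these points are covered by $O((\Delta+m_t)/r_{t+1})$ sets of diameter at most $r_{t+1}/4$.
By \eqref{eq:crude} and \eqref{eq:trivial},
the bad cells of level $t$ have total excess $O(K^5(\Delta+m_t))$.
Now sum over $t$, using $K^{30}=B/K$.
\end{proof}

\begin{lemma}\label{lem:good}
Let $t$ be a steady level with $u_t=\langle\nu,F\rangle$, and let $I$ be a reference interval.
Put $\mu=|\langle\nu,V(I)\rangle|$.
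The good cells of level $t$ assigned to $I$ have total excess
$O(|I|/K)$ if $\mu\ge2\gamma$, and $O(K|I|)$ otherwise.
\end{lemma}

\begin{proof}
Write $u=u_t$. Reversing the walk if necessary, assume $\langle\nu,V(I)\rangle=\mu$.
Let $C$ be assigned to $I$ through the parameter $s$.
Since $\diam(C)\le R/50$, Lemma~\ref{lem:strands}(iii) gives every $x\in C$
a parameter $s_x$ with $\|\pi(s_x)-x\|\le\rho$.
As $s$ is not bad, \eqref{eq:chord} yields $|s_x-s|\le5(\sigma+1)r_t$.
The interval $J=[s-Ar_t,s+Ar_t]$ lies in $I$,
and both $E(J)$ and $\int_JZ$ are $O(\delta r_t)$.
The finest intervals in the definition of $Z$ have length at most $\delta r_t$.
Hence, for $s',s''\in J$,
\begin{equation}\label{eq:flat}
\begin{aligned}
\|\pi(s'')-\pi(s')\|&=|s''-s'|\pm O(\delta r_t),\\
u(\pi(s''))-u(\pi(s'))&=\mu\,(s''-s')\pm O(\delta r_t).
\end{aligned}
\end{equation}

We first count the children of all cells assigned to $I$.
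Cover $I$ by $O(|I|/r_{t+1})$ intervals of length $r_{t+1}/8$.
Consider the points $x$ of these cells whose parameters $s_x$ lie in one such interval.
By \eqref{eq:flat} and \eqref{eq:displace},
the corresponding points $x^{(t+2)}$ form a set of diameter at most $r_{t+1}/2$
on which $u$ oscillates by $O((\mu+\gamma)r_{t+1})$.
The child containing $x$ is determined by the level-$(t+1)$ box of $x^{(t+2)}$.
So by Lemma~\ref{lem:boxes}(c), the total number of children is
\begin{equation}\label{eq:children}
O\bigl((1+\mu/\gamma)\,|I|/r_{t+1}\bigr).
\end{equation}
If $\mu<2\gamma$, the lemma follows from \eqref{eq:trivial}.

Now let $\mu\ge2\gamma$, and let $x,y\in C$ with $s_y\ge s_x$.
By \eqref{eq:flat} and \eqref{eq:displace},
\begin{align*}
u(y^{(t+2)})-u(x^{(t+2)})&\ge\mu(s_y-s_x)-O(\delta r_t),\\
\gamma\,d(x^{(t+2)},y^{(t+2)})&\le\tfrac{\mu}{2}(s_y-s_x)+O(\delta r_t).
\end{align*}
So there is a threshold $\varepsilon=\Theta(\delta r_t/\mu)$ with the following property.
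If $s_y-s_x\ge\varepsilon$, then $u(y)>u(x)$, and by Lemma~\ref{lem:boxes}(b)
the child containing $y$ does not precede the child containing $x$.
Thus along every edge of the polygon of $C$, the parameter decreases by less than $\varepsilon$.
Since $\mu\le1$, the errors in \eqref{eq:flat} are also $O(\varepsilon)$.
So a cell with $b$ children has excess $O(b\varepsilon)$.
By \eqref{eq:children}, the total is $O(|I|\,K\delta/\gamma)=O(|I|/K)$.
\end{proof}

\subsection{Eliminating degenerate intervals}

By Lemma~\ref{lem:list}, a reference interval $I$ with $\|V(I)\|_\infty\ge\kappa$
falls under the expensive case of Lemma~\ref{lem:good} in only a few phases of its round.
It remains to show that small vectors $V(I)$ are rare.

Consider an epoch with first level $\tau$ and scale $\hat r$.
Its \emph{test intervals} are the $(\tau-11)$-intervals.
A test interval $J$ is \emph{void} if $\pi(J)$ has no point within $\hat r/10$ of $X$,
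or if the endpoints of $\pi(J)$ are at distance less than $|J|/2$.
A reference interval $I$ is \emph{degenerate} if $\|V(I)\|_\infty\le\kappa$
and $I$ is not contained in a void test interval.

A reference interval that receives a good cell is not contained in a void test interval.
Indeed, every test interval containing it also contains an anchor that is not bad.
This anchor is within $\rho\le\hat r/10$ of $X$, and \eqref{eq:chord} rules out the second case.

\begin{lemma}\label{lem:degenerate}
Choose a parameter $s$ of a regular walk uniformly at random.
The expected number of epochs of the block in which some reference interval
containing $s$ is degenerate is $O(1)$.
\end{lemma}

\begin{proof}
Fix an epoch with first level $\tau$ and scale $\hat r$, and put $j=\tau-11$.
Let $J$ be one of its test intervals, and condition on $s\in J$.
We claim that with probability at least $2\kappa^2$,
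the parameter $s$ lies in no degenerate interval of this epoch or of any later one.
This is certain if $J$ is void, so assume that it is not.

Some point $z\in\pi(J)$ is within $\hat r/10$ of a cluster $Y$ of some $U_i$
in the cover at scale $\hat r$.
One endpoint of $\pi(J)$ is at distance at least $|J|/4\ge\frac32(\sigma+1)\hat r$ from $z$,
and hence more than $\hat r/3$ from $Y$.
So $\pi(J)$ contains a point at distance exactly $\hat r/3$ from $Y$.
The other clusters of $U_i$ are farther from this point.
Hence $\xi_{\hat r,i}$, which is a coordinate of $F$,
oscillates by at least $\hat r/5$ on $\pi(J)$.

Let $v_{j+1},v_{j+2},\dots$ be the corresponding coordinate of $V_{j+1}(s),V_{j+2}(s),\dots$.
The $(j+1)$-intervals have length at most $\hat r/20$.
So the absolute increments of $\xi_{\hat r,i}\circ\pi$ over those in $J$
sum to at least $\hat r/10$. This gives
\[
\mathbb E\,|v_{j+1}|\ge\frac{\hat r/10}{4r_j}=4\kappa .
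\]
Since $|v_{j+1}|\le1$, we have $|v_{j+1}|\ge2\kappa$ with probability at least $2\kappa$.
Suppose this happens, say with $v_{j+1}>0$.
Stop the martingale when it first becomes at most $\kappa$,
or at the last reference level of the block.
It is bounded by $1$, so by optional stopping it stays above $\kappa$ throughout
with probability at least $\kappa$.
In that case none of the later reference intervals containing $s$ is degenerate.
This proves the claim.

Let $N$ be the number of epochs counted in the lemma.
Whether an epoch is counted is determined by the test interval of the next epoch
that contains $s$.
Apply the claim to the epoch following the $m$-th counted one, or to the first epoch if $m=0$.
We get $\Pr[N\ge m+1]\le(1-2\kappa^2)\Pr[N\ge m]$ for all $m\ge0$.
Hence $\mathbb E N\le1/(2\kappa^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
At most five levels of each phase are not steady.
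By \eqref{eq:level}, these levels cost $O((B/K^6)\cdot K^5\ell)=O(B\ell/K)$.
The bad cells are bounded by Lemma~\ref{lem:bad}.

It remains to bound the good cells at steady levels.
Recall that the regular walks have total length $O(\ell)$.
Let $I$ be a reference interval that receives a good cell.
If $I$ is not degenerate, then $\|V(I)\|_\infty>\kappa$.
By Lemmas~\ref{lem:list} and~\ref{lem:good},
it costs $O(K|I|)$ per level in an $O(1/K^2)$ fraction of the phases of its round,
and $O(|I|/K)$ per level in the others.
These intervals contribute $O(B\ell/K)$ in total.

A degenerate interval costs $O(K|I|)$ per level.
An epoch has $B/K^2$ levels, so by Lemma~\ref{lem:degenerate}
the degenerate intervals contribute $O(K\ell\cdot B/K^2)=O(B\ell/K)$.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AA93}
N.~Alon and Y.~Azar,
{\em On-line Steiner trees in the Euclidean plane},
Discrete Comput. Geom., 10 (1993), pp.~113--121.

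\bibitem{Arora98}
S.~Arora,
{\em Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems},
J. ACM, 45 (1998), pp.~753--782.

\bibitem{BGK}
Y.~Bartal, L.-A.~Gottlieb, and R.~Krauthgamer,
{\em The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme},
in STOC 2012; arXiv:1112.0699.

\bibitem{BG89}
D.~Bertsimas and M.~Grigni,
{\em Worst-case examples for the spacefilling curve heuristic for the Euclidean traveling salesman problem},
Oper. Res. Lett., 8 (1989), pp.~241--244.

\bibitem{BBEGLPS}
M.~Bonamy, N.~Bousquet, L.~Esperet, C.~Groenland, C.-H.~Liu, F.~Pirot, and A.~Scott,
{\em Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces},
arXiv:2012.02435.

\bibitem{CS17}
G.~Christodoulou and A.~Sgouritsa,
{\em An improved upper bound for the universal TSP on the grid},
in SODA 2017.

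\bibitem{EM20}
P.~Eades and J.~Mestre,
{\em An optimal lower bound for hierarchical universal solutions for TSP on the plane},
in COCOON 2020.

\bibitem{EM23}
A.~Erschler and I.~Mitrofanov,
{\em Assouad--Nagata dimension and gap for ordered metric spaces},
Comment. Math. Helv., 98 (2023).

\bibitem{Filtser20}
A.~Filtser,
{\em Scattering and sparse partitions, and their applications},
in ICALP 2020.

\bibitem{GKSS10}
I.~Gorodezky, R.~D.~Kleinberg, D.~B.~Shmoys, and G.~Spencer,
{\em Improved lower bounds for the universal and a priori TSP},
in APPROX 2010.

\bibitem{GHR06}
A.~Gupta, M.~T.~Hajiaghayi, and H.~R\"acke,
{\em Oblivious network design},
in SODA 2006.

\bibitem{HKL06}
M.~T.~Hajiaghayi, R.~Kleinberg, and T.~Leighton,
{\em Improved lower and upper bounds for universal TSP in planar metrics},
in SODA 2006.

\bibitem{JLNRS05}
L.~Jia, G.~Lin, G.~Noubir, R.~Rajaraman, and R.~Sundaram,
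{\em Universal approximations for TSP, Steiner tree, and set cover},
in STOC 2005.

\bibitem{Jones90}
P.~W.~Jones,
{\em Rectifiable sets and the traveling salesman problem},
Invent. Math., 102 (1990), pp.~1--15.

\bibitem{Kravaris24}
C.~Kravaris,
{\em Lower bounds for the universal TSP on the plane},
arXiv preprint, 2024.

\bibitem{Liu23}
C.-H.~Liu,
{\em Assouad--Nagata dimension of minor-closed metrics},
arXiv preprint, 2023.

\bibitem{Mitchell99}
J.~S.~B.~Mitchell,
{\em Guillotine subdivisions approximate polygonal subdivisions: a simple polynomial-time
approximation scheme for geometric TSP, $k$-MST, and related problems},
SIAM J. Comput., 28 (1999), pp.~1298--1309.

\bibitem{PB89}
L.~K.~Platzman and J.~J.~Bartholdi III,
{\em Spacefilling curves and the planar travelling salesman problem},
J. ACM, 36 (1989), pp.~719--737.

\bibitem{Talwar04}
K.~Talwar,
{\em Bypassing the embedding: algorithms for low dimensional metrics},
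in STOC 2004, pp.~281--290.

\end{thebibliography}
}

\end{document}
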